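# The symplectomorphism group of the standard ball is not contractible

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 6$, the group of compactly supported symplectomorphisms of standard $\mathbb R^{2n}$ is not contractible. The same method shows that $\mathrm{Symp}(\mathbb{CP}^n)$ does not deformation retract to $PU(n+1)$ for $n=6$ and for all large $n$. It also gives a closed symplectic manifold for which Hofer's pseudo-norm on the universal cover of the Hamiltonian group is degenerate.

## 1. Results

Give $\mathrm{Symp}_c(\mathbb R^{2n})$ the usual direct limit $C^\infty$ topology. By rescaling, it has the same weak homotopy type as the corresponding group of the open ball.

### Previous results

The group $\mathrm{Symp}_c(\mathbb R^{2n})$ is contractible for $n=1$ (Smale [Sm]) and $n=2$ (Gromov [Gr]). In these dimensions $PU(n+1)\to \mathrm{Symp}(\mathbb{CP}^n)$ is also a homotopy equivalence. Whether these two statements persist in higher dimensions is a long-standing problem. To my knowledge, neither has been decided for any $n\geq3$.

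The closest results are the following.

- Casals, Keating and Smith [CKS] found nontrivial homotopy classes for a *non-standard* symplectic form on the ball, and left the standard form open. See [DU] for the open problem about $\pi_0$.
- Dimitroglou Rizell and Evans [DE] found nontrivial higher homotopy in $\mathrm{Symp}_c(T^*S^n)$.
- Reznikov [Re] proved that $PU(n+1)\to\mathrm{Symp}(\mathbb{CP}^n)$ is injective on rational homotopy.

### New results

For an odd prime $p$, let $P^j=S^{j-1}\cup_p e^j$ and $\pi_j(-;\mathbb Z/p)=[P^j,-]$. If this set is nontrivial, then so is $\pi_{j-1}$ or $\pi_j$.

**Theorem A.**

1. For every $n\ge6$, the group $\mathrm{Symp}_c(\mathbb R^{2n})$ has infinitely many nonzero homotopy groups.
2. Suppose $n\ge7$, $j\ge2$ and $j+2n\in\{30,42,54,\dots\}$. Then the map
$$\pi_j(\mathrm{Symp}_c(\mathbb R^{2n});\mathbb Z/7)\to\pi_j(\mathrm{Diff}_c(\mathbb R^{2n});\mathbb Z/7)$$
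is nonzero.

For example, $\pi_1$ or $\pi_2$ of $\mathrm{Symp}_c(\mathbb R^{28})$ is nonzero.

**Theorem B.** The inclusion of $PU(n+1)$ into the identity component of $\mathrm{Symp}(\mathbb{CP}^n)$ is not a weak homotopy equivalence if $n+1$ is a prime congruent to $7$ modulo $8$. The same holds for all sufficiently large $n$.

For $\gamma\in\pi_1\mathrm{Ham}(M)$, let $\ell(\gamma)$ be the infimum of the Hofer lengths $\int_0^1(\max H_t-\min H_t)\,dt$ of loops representing $\gamma$. Positive lower bounds are known for various loops, while $\ell$ vanishes identically on Liouville manifolds; see [Po, Mc]. I know of no earlier *closed* manifold on which $\ell$ vanishes on a nonzero class.

**Theorem C.** There is a closed symplectic $26$-manifold $M$ and a class $\gamma\in\pi_1\mathrm{Ham}(M)$ with $\ell(\gamma)=0$ which is nonzero even in $\pi_1\mathrm{Diff}(M)$. Hence Hofer's pseudo-norm on $\widetilde{\mathrm{Ham}}(M)$ is degenerate.

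This paper does not decide the cases $n=3,4,5$, nor whether $\mathrm{Symp}_c(\mathbb R^{2n})$ is connected.

### Method and credit

Kislev [Ki] constructs compactly supported loops as quotients $g^{-1}f$ of two families with the same germ at the end of an open manifold. The construction is governed by the homotopy class of a derivative in $Sp(2n)$, and shrinking makes the correction arbitrarily cheap.

A similar cancellation occurs here at the end of $\mathbb R^{2n}$ and of $T^*S^6$. Our two families are a cotangent lift and a conjugate of it. The invariant that survives comes from the derivative, and shrinking gives Theorem C.

We borrow the following ideas:

- the commutator of the Milnor–Munkres pairing, and the symplectic Gromoll map, as in [CKS];
- the commutator of a cotangent lift with a Dehn twist [DE];
- Milnor's topologically trivial vector bundle over a mod $7$ Moore space [Mi];
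- the use of periodicity in Morlet's model of disc diffeomorphisms [CSS1].

**Conventions.** A *family* is a based map from a finite complex. Compactly supported families and their homotopies have supports in a common compact set. When needed, families are perturbed to be smooth in manifold parameters and constant near the base point. We write $V^+$ for the one-point compactification, so $V^+=V\sqcup\{*\}$ if $V$ is compact.

## 2. Diffeomorphisms of discs

Let $\mathcal D_n$ be the group of diffeomorphisms of $\mathbb R^n$ supported in the unit ball, with $n\geq 6$. Morlet's theorem gives
$$\mathcal D_n\simeq\Omega^{n+1}(Top(n)/O(n)).$$
Under this equivalence, the derivative $\mathcal D_n\to\Omega^nGL_n(\mathbb R)$ is induced, up to sign, by $Top(n)/O(n)\to BO(n)$. The Gromoll homomorphism to the group of homotopy spheres,
$$\pi_k\mathcal D_n\to\Theta_{n+k+1}=\pi_{n+k+1}(Top/O),$$
is induced by stabilisation. See [BL1, KS, CSS2].

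Call $(n,p)$ *admissible* if $p\equiv7\pmod 8$ is prime, $6\le n<p$, and $\pi_p(Top(n)/O(n))$ contains an element of order $p$ with nonzero image in $\Theta_p$.

**Lemma 1.** The pair $(p-1,p)$ is admissible for every prime $p\equiv7\pmod8$. Every sufficiently large $n$ belongs to an admissible pair.

*Proof.* By [KM], $|\Theta_p|$ is divisible by $2^{(p-1)/2}-1$. This is divisible by $p$, since $2$ is a square modulo $p$. The first claim follows from the isomorphism $\pi_0\mathcal D_{p-1}\cong\Theta_p$ of Smale and Cerf [Ce].

For $n$ large and $1\le k\le n/4$, the Gromoll homomorphism is split surjective after inverting $2$. This is the Burghelea–Lashof splitting [BL2], applied within Igusa's stable range [Ig]. By the prime number theorem for arithmetic progressions, there is a prime $p\equiv7\pmod8$ with $n+1<p<5n/4$. Take $k=p-n-1$. ∎

The second claim is used only for the last sentence of Theorem B.

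For a family $\phi:X\to\mathcal D_n$, let $\xi_\phi$ be the real vector bundle over $\Sigma X\wedge S^n$ clutched by $d\phi$.

**Proposition 2.** Let $(n,p)$ be admissible, let $r\ge1$, and put $a=\frac{p+1}2+r(p-1)$. There is a family $\phi:P^{2a-n-1}\to\mathcal D_n$ such that $\xi_\phi\otimes\mathbb C-n$ generates $\widetilde K(P^{2a})=\mathbb Z/p$.

*Proof.* Extend the given element of order $p$ to a map $P^{p+1}\to Top(n)/O(n)$. We claim that its composite to $BO$ is essential.

Otherwise the composite to $Top/O$ lifts to $Top$, and $\pi_p(Top)$ has an element of order $p$. But there is an exact sequence
$$0\to\pi_{p+1}(G/Top)=\mathbb Z\to\pi_p(Top)\to\pi_p^s,$$
and $\pi_p^s$ has no $p$-torsion because $p<2p-3$. This proves the claim.

Since $\widetilde{KO}(P^{p+1})$ is a $p$-group, the complexified bundle is also stably nontrivial. For $k\ge3$ there are Adams maps $P^{k+2p-2}\to P^k$ inducing isomorphisms in $K$-theory [Ad, CN]. Precompose with $r$ of them, and take the adjoint under Morlet's equivalence. ∎

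On $\mathbb R^{2n}=T^*\mathbb R^n$, consider the cotangent lift
$$A_\phi(x,y)=(\phi(x),\,d\phi(x)^{-T}y).$$

**Lemma 3.** There is a deformation $A^s_\phi$ from $A_\phi$ to the identity through homeomorphisms supported in $\{|x|\le2\}$. It is continuous in $(s,\phi)$ and constant when $\phi=\mathrm{id}$.

*Proof.* First use the polar decomposition $d\phi=RS$. The matrices $RS^u$, $-1\le u\le1$, deform the fibre map $d\phi^{-T}$ to $d\phi$.

Next put $\rho(x)=\max(0,2-|x|)$ and use the maps
$$(x,y)\mapsto\Big(\phi(x),\ \frac{\phi(x+u\rho(x)y)-\phi(x)}{u\rho(x)}\Big),\qquad 0\le u\le1.$$
The quotient means $d\phi(x)y$ where $u\rho(x)=0$.

At $u=1$ the formula makes sense for any *homeomorphism* $\phi$ supported in the unit ball, if we take the identity where $\rho=0$. It is jointly continuous there: near a point with $|x|=2$, every such $\phi$ fixes both $x$ and $x+\rho(x)y$. Finally, replace $\phi$ by $x\mapsto v\phi(x/v)$ and let $v$ decrease from $1$ to $0$. ∎

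## 3. Dimension twelve and projective spaces

Fix $(n,p)$, $r$ and $\phi$ as in Proposition 2, and put $X=P^{2a-n-1}$. Exchanging the roles of $x$ and $y$ gives symplectomorphisms
$$B_\psi(x,y)=(d\psi(y)^{-T}x,\ \psi(y)).$$

Suppose $A$ is supported in $\{|x|\le2\}$ and $B$ in $\{|y|\le2\}$. Let $D$ be the intersection of these two sets. Then $AB=BA$ outside the compact set $D\cup A^{-1}D\cup B^{-1}D$. Thus $A$ and $B^{-1}AB$ have the same germ at infinity, and we obtain a family
$$C:X\wedge X\to\mathrm{Symp}_c(\mathbb R^{2n}),\qquad C(k,l)=A_{\phi_k}^{-1}B_{\phi_l}^{-1}A_{\phi_k}B_{\phi_l}.$$

**Proposition 4.** For $n\le N\le p$, the derivative
$$DC:X\wedge X\wedge S^{2n}\to Sp(2n,\mathbb R)\simeq U(n)\subset U(N)$$
is not null-homotopic.

*Proof. Step 1: $DC$ is a Samelson product.* Consider pairs $(f,\Phi)$, where $f$ is a homeomorphism of $\mathbb R^{2n}$ and $\Phi:\mathbb R^{2n}\to Sp(2n,\mathbb R)$ is continuous. They form a group under
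$$(f,\Phi)(g,\Psi)=(fg,(\Phi\circ g)\Psi).$$
The support observation above applies to such pairs.

Deform $(A_\phi,DA_\phi)$ to $(\mathrm{id},m(x))$, where $m=\mathrm{diag}(d\phi,d\phi^{-T})$. For the first entry use Lemma 3. For the second, scale the off-diagonal block to zero, which keeps the matrix symplectic. Do the same for $B$.

The commutators stay compactly supported throughout. So $DC$ is homotopic to
$$(k,l,x,y)\mapsto m_k(x)^{-1}m_l(y)^{-1}m_k(x)m_l(y).$$
Up to homotopy, $m$ is the clutching function of $\xi_\phi\otimes\mathbb C$.

Suppose this Samelson product is null in $U(N)$. Then the adjoint Whitehead product in $BU(N)$ vanishes. Hence there is a rank $N$ complex bundle $E$ over $P^{2a}\times P^{2a}$ whose restriction to each axis is stably $\xi_\phi\otimes\mathbb C$.

*Step 2: there is no such bundle.* Let $x_1,x_2$ be the reduced classes of these two restrictions. By the Künneth theorem, $\widetilde K(P^{2a}\times P^{2a})$ has $\mathbb F_p$-basis $x_1,x_2,x_1x_2$. Therefore
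$$E=N+x_1+x_2+c\,x_1x_2\quad\text{for some }c\in\mathbb F_p.$$

On $\widetilde K(S^{2b})$, products vanish and $\psi^k=k^b$. Thus the total exterior power is
$$\lambda_{-t}(w)=1-f_b(t)w,\qquad f_b(t)=\sum_{k\ge1}k^{b-1}t^k.$$
The classes $x_i$ are pulled back from $S^{2a}$, and $x_1x_2$ is pulled back from $S^{4a}$. So the coefficient of $x_1x_2$ in $\lambda_{-t}(E)$ is
$$(1-t)^N\big(f_a^2-c f_{2a}\big)\in\mathbb F_p[[t]].\tag{1}$$
Since $E$ is a vector bundle, (1) must be a polynomial.

For $0<d<p$, the series $\sum k^dt^k$ is a rational function over $\mathbb F_p$ with a pole of order exactly $d+1$ at $t=1$. Indeed, $k^d$ equals $d!\binom{k+d}{d}$ plus terms of lower degree.

Modulo $p-1$ we have $a-1\equiv\frac{p-1}2$ and $2a-1\equiv1$. Hence $f_a^2$ has a pole of order $p+1$, while $f_{2a}$ has a pole of order $2$. As $N\le p$, expression (1) has a pole at $t=1$, a contradiction. ∎

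**Proof of Theorem A for $n=6$.** Take $p=7$, so $X=P^{12r+1}$. By Proposition 4, $C$ is essential. Apart from its base point, $X\wedge X$ has cells only in dimensions $24r$, $24r+1$ and $24r+2$. So one of these three homotopy groups is nonzero, for every $r\geq1$. ∎

**Proof of Theorem B.** Let $(n,p)$ be admissible and put $X'=X\wedge X$. We first attach an invariant to any family $f:X'\to\mathrm{Symp}(\mathbb{CP}^n)$.

Since $X'$ is $2$-connected, $f$ lifts to a family of automorphisms of $\mathcal O(1)$, uniquely up to homotopy. Make $df$ unitary by polar decomposition. We obtain automorphisms, covering $f$, of
$$(T\mathbb{CP}^n\oplus\mathbb C)\otimes\mathcal O(-1)\cong\mathbb{CP}^n\times\mathbb C^{n+1}.$$
Their matrices define a homotopy invariant
$$\delta(f):X'\wedge(\mathbb{CP}^n)^+\to U(n+1).$$

If $f$ takes values in $PU(n+1)$, it lifts to $SU(n+1)$. The displayed isomorphism is $SU(n+1)$-equivariant, so $\delta(f)$ then factors through the projection to $X'$.

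Now rescale $C$ and implant it in a Darboux ball. The ball is contractible, so the choice of frames over it is immaterial. Therefore
$$\delta(C)\simeq(DC\oplus1)\circ(\mathrm{id}\wedge q),$$
where $q:(\mathbb{CP}^n)^+\to S^{2n}$ collapses the complement of the ball. This map is constant over a point outside the ball. If $C$ could be deformed into $PU(n+1)$, then $\delta(C)$ would factor through $X'$ up to homotopy, and so would be null.

The symmetric product map $(S^2)^n\to\mathbb{CP}^n$ has degree $n!$, and the top cell of $(S^2)^n$ splits off after one suspension. Since $X'$ is a suspension, we get a composite
$$X'\wedge S^{2n}\to X'\wedge(\mathbb{CP}^n)^+\xrightarrow{\mathrm{id}\wedge q}X'\wedge S^{2n}$$
inducing multiplication by $n!$ on reduced homology. This homology is $p$-torsion and $n<p$, so the composite is a homotopy equivalence.

Hence $\delta(C)$ is essential, by Proposition 4 with $N=n+1$. So $C$ cannot be deformed into $PU(n+1)$, and Lemma 1 completes the proof. ∎

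## 4. Three tools

From now on $p=7$. We use the families $\phi:P^{12r+1}\to\mathcal D_6$ of Proposition 2, for which $a=6r+4$.

### 4.1 The smoothing invariant

A *trivialised family* on a manifold $V$ is a family $f:X\to\mathrm{Diff}_c(V)$ together with a null-homotopy in $\mathrm{Homeo}_c(V)$. Let $E\to\Sigma X$ be the smooth $V$-bundle clutched by $f$. The null-homotopy gives a fibrewise homeomorphism $h:\Sigma X\times V\to E$.

The map $h$ identifies the microbundles underlying $\mathrm{pr}^*TV$ and $h^*T^{\rm vert}E$. This identification is the identity over the base point and near infinity in $V$. So the difference
$$h^*T^{\rm vert}E-\mathrm{pr}^*TV$$
is a stable vector bundle over $\Sigma X\wedge V^+$ with a topological trivialisation. It defines a class
$$\sigma(f)\in[\Sigma X\wedge V^+,Top/O],$$
which is a homotopy invariant of the trivialised family. Write $\bar\sigma(f)$ for its image in $\widetilde{KO}$. We use four properties.

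**(S1)** If $V$ is stably framed, then $\bar\sigma(f)$ is, up to sign, clutched by the matrix of $df$. This holds because $T^{\rm vert}E$ is clutched by $df$.

**(S2)** If $V=\mathbb R^d$ and $f$ is null in $\mathrm{Diff}_c(V)$, then $\sigma(f)=0$. Indeed, by the Alexander trick the topological null-homotopy is unique up to homotopy.

**(S3)** Let $e_b:V\to V'$ be open embeddings parametrised by a compact manifold $B$. The family $e_bfe_b^{-1}$ over $X\wedge B^+$, extended by the identity, has invariant $\sigma(f)\circ(\mathrm{id}\wedge e^!)$. Here $e^!:B^+\wedge V'^+\to V^+$ is the collapse map. This holds because $e_b$ identifies the defining data over its image, and the data are trivial elsewhere.

**(S4)** Let $Z$ be a manifold and $g:X\wedge Z^+\to\mathrm{Diff}_c(V)$ a trivialised family. Put $\hat g_k(z,v)=(z,g_{k,z}v)$. Then $\sigma(\hat g)=\sigma(g)$.

To check (S4), note that on the tangent microbundle at $(z,v)$ the trivialisation has the form $(z',v')\mapsto(z',h_{z'}v')$. Slide the subscript $z'$ to $z$ along a short geodesic. This deforms the data for $\hat g$ to the sum of the data for $g$ and the identity of $TZ$.

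### 4.2 Trading parameters for dimensions

**Lemma 5.** Let $(Z,\omega_Z)$ and $(W,d\lambda)$ be symplectic manifolds. Let $g:X\wedge Z^+\to\mathrm{Symp}_c(W)$ be smooth in $z$ and trivial for $z$ outside a compact set. Put $\Omega_\varepsilon=\omega_Z+\varepsilon\,d\lambda$.

For small $\varepsilon\ge0$ there are families $g^\varepsilon:X\to\mathrm{Diff}_c(Z\times W)$, smooth in $\varepsilon$ and with a common compact support, such that:

- $g^\varepsilon$ preserves $\Omega_\varepsilon$;
- $g^\varepsilon$ is homotopic to $\hat g$;
- $g^0$ preserves the coordinate $z$.

*Proof.* The form $\beta=\hat g^*\lambda-\lambda$ has compact support, and $d\beta$ vanishes on each $\{z\}\times W$. The path $\Omega_\varepsilon+u\varepsilon\,d\beta$, $0\le u\le1$, joins $\Omega_\varepsilon$ to $\hat g^*\Omega_\varepsilon$.

Split Moser's equation for a vector field $v=(v_Z,v_W)$ into components, and divide the $W$-component by $\varepsilon$. This gives
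$$\iota_{v_Z}\omega_Z+u\varepsilon(\iota_vd\beta)_Z=-\varepsilon\beta_Z,\qquad
\iota_{v_W}d\lambda+u(\iota_{v_Z}d\beta)_W=-\beta_W.$$
At $\varepsilon=0$ this linear system is triangular and invertible, and gives $v_Z=0$. By compactness, it has a unique solution for all small $\varepsilon$. The solution is smooth in $\varepsilon$ and vanishes where $\beta$ does. If $\mu_u$ is its flow, take $g^\varepsilon=\hat g\circ\mu_1$. ∎

For $W=T^*S^6$ or $\mathbb R^{14}$ and $\varepsilon>0$, a dilation of $W$ identifies $\Omega_\varepsilon$ with $\Omega_1$.

### 4.3 A family on $T^*S^6$

Let $W=T^*S^6$, with $S^6=\mathbb R^6\cup\{\infty\}$. Let $\pi:W\to S^6$ be the projection and $F$ the fibre over $\infty$. Extend $A_\phi$ and $A_\phi^s$ to $W$ by the identity.

Let $\tau$ be the Dehn twist. It moves a covector $v$ by the unit-speed geodesic flow, for a time that decreases from $\pi$ to $0$ as $|v|$ grows. In particular, $\pi\circ\tau:F^+\to S^6$ has degree $\pm1$. Following [DE], put
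$$c=\tau^{-1}A_\phi\tau A_\phi^{-1}:P^{12r+1}\to\mathrm{Symp}_c(W).$$
Replacing $A_\phi$ by $A_\phi^s$ makes $c$ a trivialised family.

**Lemma 6.** The restriction of $\bar\sigma(c)$ to $\Sigma P^{12r+1}\wedge F^+=P^{2a}$ is $\pm2(\xi_\phi-6)$. In particular, its complexification is nonzero.

*Proof.* Choose a stable framing of $W$ which is standard over $\{|x|\le2\}$, and use (S1). Since $A_\phi$ is the identity near $F$, for $v\in F$ we have
$$Dc(v)=D\tau^{-1}(A_\phi\tau v)\cdot DA_\phi(\tau v)\cdot D\tau(v).$$
In the first factor, deform $A_\phi$ to the identity by Lemma 3. We obtain the conjugate of $DA_\phi(\tau v)$ by $D\tau(v)$. Since $F$ is contractible, a homotopy removes the conjugation.

Finally, $DA_\phi$ deforms to $(d\phi\oplus d\phi)\circ\pi$, and $\pi\circ\tau$ has degree $\pm1$ on $F^+$. All these homotopies are based and compactly supported in $F$. ∎

## 5. Proof of Theorem A for $n\ge7$

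### 5.1 An obstruction

Recall that $\pi_{11}^s=\mathbb Z/504$ is the image of the $J$-homomorphism. The complex $e$-invariant detects its $7$-primary part [Ad].

**Lemma 7.** Suppose the stable class of $\nu\in\pi_{19}(S^8)$ has nonzero $7$-primary part. Put $Y=S^8\cup_\nu e^{20}$. If a stable real vector bundle over $P^{12r}\wedge Y$ is topologically trivial, then its restriction to $P^{12r}\wedge S^8$ is trivial.

*Proof.* Oriented topological bundles have Sullivan's natural stable Thom class $\Delta$ in $KO[\frac12]$-theory. Its character is the ordinary Thom class times $L^{-1}$, where $L$ is the Hirzebruch class [Su; MM, Ch. 5].

Complexify, localise at $7$, and define $\theta$ by $\psi^3\Delta=\theta\Delta$, using the stable Adams operation. Then $\theta=1$ for topologically trivial bundles.

Write $\mathsf B_b$ for the Bernoulli numbers. We have
$$\log\frac{x}{\tanh x}=\sum_{b>0\text{ even}}2^b(2^b-2)\frac{\mathsf B_b}{b}\,\frac{x^b}{b!}.$$
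So for a reduced complex class $\eta$ over a suspension,
$$\mathrm{ch}(\theta(\eta_{\mathbb R})-1)=\sum_{b>0\text{ even}} t(b)\,\mathrm{ch}_b(\eta),\qquad t(b)=(2^b-2)\,(1-3^b)\,2^b\,\frac{\mathsf B_b}{b}.$$

For $b\equiv4\pmod6$, Kummer's congruence gives $\mathsf B_b/b\equiv-1/120\pmod7$. Thus $t(b)/(2^b-2)$ is a $7$-adic unit whose residue does not depend on such $b$. Also $7\mid 2^b-2$ and $2^{a+6}-2^a=63\cdot2^a$. Consequently
$$t(a)\equiv t(a+6)\equiv0\pmod7,\qquad v_7\big(t(a+6)-t(a)\big)=1.\tag2$$

The group $\widetilde K(S^{12r}\wedge Y)$ has a basis $\eta_0,\eta_1$ with
$$\mathrm{ch}\,\eta_0=y_0+e\,y_1,\qquad \mathrm{ch}\,\eta_1=y_1.$$
Here $y_0,y_1$ are integral generators in degrees $2a$ and $2a+12$. By hypothesis, $v_7(e)=-1$. The group $\widetilde K(P^{12r}\wedge Y)$ is the reduction of this group modulo $7$.

Since $\widetilde{KO}(P^{12r}\wedge Y)$ is a $7$-group, realification is surjective. Our bundle is therefore pulled back from some $(u\eta_0+v\eta_1)_{\mathbb R}$. For this class,
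$$\theta-1=t(a)u\,\eta_0+\Big(t(a+6)v+\big(t(a+6)-t(a)\big)eu\Big)\eta_1.$$
By (2), this is congruent modulo $7$ to a unit times $u\eta_1$. Topological triviality forces $7\mid u$, so the restriction to $P^{12r}\wedge S^8$ is trivial. ∎

### 5.2 A family of embeddings

Let $V=\mathbb R^2\times T^*S^6=T^*(\mathbb R\times S^6)$. As a vector bundle over $S^6$ it is trivial of rank $8$. A tubular neighbourhood of $S^6\subset\mathbb R^7$ gives a symplectic embedding $i:V\to\mathbb R^{14}$.

After inverting $2$, both $\pi_{11}U(7)=\mathbb Z$ and $\pi_{11}SO(7)$ surject onto $\pi_{11}SO(14)=\pi_{11}SO$. So we can choose $\alpha\in\pi_{11}U(7)$, a power of $2$ times a generator, whose image in $\pi_{11}(SO(14)/SO(8))$ is zero. The class $J(\alpha)$ has nonzero $7$-primary part.

Represent $\alpha$ by a map $S^5\times S^6\to U(7)$ equal to the identity outside a small disc. For $b\in S^5$, put $\Phi_b=\alpha(b,\cdot)\,di$ on $TV|_{S^6}$.

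**Lemma 8.** There are a tubular neighbourhood $\mathcal N$ of $S^6$ in $V$ and symplectic embeddings $e_b:\mathcal N\to\mathbb R^{14}$, $b\in S^5$, whose derivatives along $S^6$ are homotopic, as a family, to $\Phi_b$.

*Proof.* The maps $\Phi_b|_{TS^6}$ are isotropic monomorphisms. By the choice of $\alpha$, this family is homotopic through real monomorphisms to $di|_{TS^6}$. It is therefore a family of formal isotropic embeddings.

These embeddings are subcritical, since $6<7$. Gromov's parametric $h$-principle says that a family of formal subcritical isotropic embeddings into $\mathbb R^{2n}$ deforms, through formal ones, to a family of genuine isotropic embeddings [EM, Theorem 12.4.1].

Lift the resulting homotopy of isotropic monomorphisms to a homotopy of symplectic isomorphisms starting at $\Phi_b$. Then apply the isotropic neighbourhood theorem with parameters. ∎

Consider the composite of collapse maps
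$$S^{19}\to(S^5)^+\wedge S^{14}\xrightarrow{e^!}\mathcal N^+\simeq S^8\vee S^{14}.\tag3$$
The first map comes from the standard framed $S^5\subset\mathbb R^{19}$. Since $\pi_{19}(S^{14})=0$ and the first mixed Whitehead product has degree $21$, the composite factors through the compactified fibre $S^8$. Call the resulting class $\nu\in\pi_{19}(S^8)$.

By the Pontryagin–Thom construction, $\nu$ is represented by $S^5\times S^6$ with the framing determined by $de_b$. For the constant family $i$, this framing bounds, because that of $S^5$ does. Our framing differs from it by $\alpha$ on a disc. Hence $\nu=\pm J(\alpha)$ stably, and Lemma 7 applies to $\nu$.

### 5.3 Conclusion

Write $P^{12r+1}=P^{12r-1}\wedge(\mathbb R^2)^+$ and apply Lemma 5 to $c$. This gives a trivialised family $g:P^{12r-1}\to\mathrm{Symp}_c(V)$. Conjugating by a conformally symplectic dilation, we arrange that $g$ and its trivialisation are supported in $\mathcal N$.

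Restrict $\sigma(g)$ to the compactified fibre to get a class
$$x:P^{12r}\wedge S^8\to Top/O.$$
By (S4) and Lemma 6, the image of $x$ in $\widetilde{KO}$ is nonzero.

Form the family $e_bge_b^{-1}$ over $P^{12r-1}\wedge(S^5)^+$. Precompose with the map induced by the standard collapse $S^6\to S^1\wedge(S^5)^+$. We obtain
$$f:P^{12r+4}\to\mathrm{Symp}_c(\mathbb R^{14}).$$
Since $Top/O$ is an infinite loop space, we may compute its invariant stably. Then (S3) and (3) give
$$\sigma(f)=\pm\, x\circ(\mathrm{id}\wedge\nu).$$

If this were zero, $x$ would extend over $P^{12r}\wedge Y$. The extension would be a topologically trivial vector bundle with nontrivial restriction to $P^{12r}\wedge S^8$, contradicting Lemma 7. So $\sigma(f)\ne0$.

Finally, let $n\ge7$, $j\ge2$ and $j+2n=12r+18$. Then $P^{12r+4}=P^j\wedge(\mathbb R^{2n-14})^+$. Lemma 5 turns $f$ into a family $P^j\to\mathrm{Symp}_c(\mathbb R^{2n})$. Its invariant is nonzero by (S4), so it is essential in $\mathrm{Diff}_c(\mathbb R^{2n})$ by (S2).

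This proves part 2 of Theorem A. Letting $r$ vary proves part 1 for $n\geq7$. ∎

## 6. Proof of Theorem C

**The manifold.** Let $\mathrm{Nil}$ be the circle bundle over $T^2$ with Euler number $7$, and put $Z=\mathrm{Nil}\times T^{11}$. This is a Kodaira–Thurston manifold times $T^{10}$, so it is symplectic and parallelisable. Let
$$Q=\{z_0^2=z_1^2+\dots+z_7^2\}\subset\mathbb{CP}^7,\qquad M=Z\times Q.$$
The real locus of $Q$ is a Lagrangian $S^6$. It meets
$$\Lambda=\{z_0=z_1,\ z_2=iz_3,\ z_4=iz_5,\ z_6=iz_7\}\cong\mathbb{CP}^3$$
transversely in one point.

A degree one map $T^2\to S^2$ is covered by a bundle map from $\mathrm{Nil}$ to the lens space $L^3=L(7,1)$. Using ten of the circle factors, define
$$u:Z\to L^3\times T^{10}\to L^3\wedge S^{10}\simeq P^{12}\vee S^{13}\to P^{12}.$$
The splitting exists because $\pi_{12}(P^{12})=0$.

The generator of $\widetilde K(L^3)=\mathbb Z/7$ has nonzero pullback to $\mathrm{Nil}$: its first Chern class has order $7$ there, by the Gysin sequence. The Künneth theorem now shows that $u^*$ is injective on $\widetilde K(P^{12})$.

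**The loop.** Take $r=1$ and
$$g=c\circ(\mathrm{id}\wedge u):S^1\wedge Z^+\to\mathrm{Symp}_c(W),\qquad W=T^*S^6.$$
Lemma 5 gives loops $g_t^\varepsilon$ preserving $\Omega_\varepsilon$. Let $v_t^\varepsilon$ be their generating vector fields.

The Thom isomorphism gives $H_c^1(Z\times W)=0$. Hence $\iota_{v_t^\varepsilon}\Omega_\varepsilon=dH_t^\varepsilon$, with $H_t^\varepsilon$ supported in a fixed compact set.

The one-form $\iota_{v_t^\varepsilon}\Omega_\varepsilon$ is smooth in $\varepsilon$. It vanishes at $\varepsilon=0$, because $v_t^0$ is tangent to $W$ and $\Omega_0=\omega_Z$. Therefore
$$\max|H_t^\varepsilon|=O(\varepsilon).$$

Multiplication by $\varepsilon$ in the cotangent fibres identifies $\Omega_\varepsilon$ with $\Omega_1$. For small $\varepsilon>0$, it carries the support into $Z$ times a Weinstein neighbourhood of $S^6\subset Q$.

We obtain Hamiltonian loops in $M$ of length $O(\varepsilon)$. They depend continuously on $\varepsilon$, so they represent a single class $\gamma$, and $\ell(\gamma)=0$.

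**Nontriviality.** Let $E\to S^2$ be the $M$-bundle of this loop, with the topological trivialisation $h$ coming from that of $c$. Put
$$\zeta=h^*T^{\rm vert}E-\mathrm{pr}^*TM\in KO(S^2\times M).$$
By (S3) and (S4), $\zeta$ is the pullback of $\bar\sigma(c)$ under $u$ and the collapse $Q\to W^+=F^+\cup e^{12}$.

On $\Lambda$, this collapse deforms to a map $\Lambda\to F^+$ of degree $\pm1$. By Lemma 6, the restriction of $\zeta\otimes\mathbb C$ to $S^2\times Z\times\Lambda$ is therefore the product of three classes:

- the Bott class of $S^2$;
- the pullback by $u$ of a generator of $\widetilde K(P^{12})$;
- the top-cell class of $\mathbb{CP}^3$.

The first and third belong to bases of the free groups $K(S^2)$ and $K(\mathbb{CP}^3)$. So $\zeta\ne0$ by the Künneth theorem.

Suppose $\gamma$ were trivial in $\pi_1\mathrm{Diff}(M)$. Then $E$ would be smoothly trivial. We would have $h^*T^{\rm vert}E=w^*TM$ for some map $w:S^2\times M\to M$ equal to the identity on one fibre.

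Let $\kappa=c_1(\mathcal O(1))\in H^2(M)$, and let $s$ generate $H^2(S^2)$. Then $w^*\kappa=\kappa+ms$ for some integer $m$, and
$$0=w^*(\kappa^7)=7m\,s\,\kappa^6.$$
Hence $m=0$, and $w^*\mathcal O(1)\cong\mathrm{pr}^*\mathcal O(1)$.

Stably, $TM$ is the realification of $8\,\mathcal O(1)-\mathcal O(2)$. It follows that $w^*TM$ and $\mathrm{pr}^*TM$ are stably isomorphic. Thus $\zeta=0$, a contradiction. ∎
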